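\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathcal N}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hG}{\widehat G}
\newcommand{\hGa}{\widehat\Gamma}
\newcommand{\Ht}{\widetilde H}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}

\title{Bose--Einstein condensation in every lightly doped Mott insulator of the Bose--Hubbard model in dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Mott insulator of the Bose--Hubbard model turns directly into a Bose--Einstein condensate upon doping. In dimension $d\ge3$, and for all values of the hopping and the interaction for which a Mott phase exists, the ground state at any sufficiently close but different density has off-diagonal long-range order in the thermodynamic limit. The condensate density is bounded above and below by constant multiples of the density of added particles or holes, as predicted by Fisher, Weichman, Grinstein and Fisher. Neither a large coordination number nor a small coupling is needed. We also show that the Mott lobes contain those of mean-field theory, which gives an explicit range of parameters for the transition. The main tool is an infrared bound that does not rely on reflection positivity in space. We derive it by writing two copies of the model as a double monomer--dimer model and discarding the short loops, which carry the quantum fluctuations of the insulator.
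\end{abstract}

\section{Introduction}

\subsection{Context}

According to Fisher, Weichman, Grinstein and Fisher \cite{FWGF}, the ground state phase diagram of the Bose--Hubbard model consists of incompressible Mott lobes surrounded by a superfluid. In the absence of disorder, no other phase should lie in between. Particles or holes added to a Mott insulator are expected to condense, however small their density is, and the condensate density should be proportional to theirs. This is the generic Mott--superfluid transition.

Rigorous results have mostly concerned the insulator, or limits in which mean-field theory becomes exact. The model on the complete graph was solved in \cite{BD}. Farhat, Périce and Petrat \cite{FPP} recently proved that the ground state energy per site converges to the mean-field energy as the coordination number tends to infinity. They name the phase transition as their motivation, but energy asymptotics cannot decide whether a given lattice has long-range order. Fernández, Fröhlich and Ueltschi \cite{FFU} located the boundary of a Mott lobe to first order in the hopping, for a model with at most two bosons per site, and left condensation beyond this boundary as a conjecture.

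The classical proofs of condensation use infrared bounds obtained from reflection positivity \cite{FSS,DLS,KLS}. They apply to hard-core bosons at half filling, for which a transition driven by a staggered potential was established in \cite{ALSSY}. The method depends on particle--hole symmetry, which is lost both at finite interaction and under doping. A proof of condensation for the dilute hard-sphere gas, based on rerouting particles along random paths, has recently been announced in \cite{OAI}. There the gas is dilute relative to the vacuum.

A doped Mott insulator is dilute only relative to a correlated state. This state is not explicit, and it contains virtual particle--hole pairs whose density can be arbitrarily large compared to the doping. In this paper we prove condensation in this situation, on the cubic lattice in any fixed dimension $d\ge3$. The only assumption on the undoped system is that it is incompressible.

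We work with a representation of the model by matchings. Bravyi and Gosset \cite{BG} used such a representation of quantum XY ferromagnets for algorithmic purposes. Exchanging paths between two matchings is a standard technique for the monomer--dimer model of \cite{HL}, see, e.g., \cite{vdB}, and is analogous to the switching lemmas for the Ising and XY models \cite{Aiz,vEL}. Long-range order for isotropic dimer models was proved by reflection positivity in \cite{Tag}, see also \cite{KTW}. Our new observation is that an infrared bound follows from the positivity of a sum of squares over the loops of two superposed matchings, and that the short loops can be left out of this sum. The bound is then proportional to the doping, up to an arbitrarily small power, instead of to the total density.

\subsection{Model}

Let $V=(\mathbb Z/L\mathbb Z)^d$, with coordination number $z=2d$. We write $x\sim y$ for nearest neighbours and $|\cdot|$ for the maximum distance, both on $V$ and on $V\times\mathbb R$. On the bosonic Fock space over $V$, let $\N_x=a_x^*a_x$ and $\N=\sum_x\N_x$. For $J,U>0$ we set
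\begin{align}
H&=-\frac Jz\sum_{x}\sum_{y\sim x}a_y^*a_x+J\N+\frac U2\sum_x\N_x(\N_x-1),\\
H_{\mu,h}&=H-\mu\N-h\sum_x(a_x+a_x^*).
\end{align}
Thus $H_{\mu,0}$ is the Hamiltonian of \cite{FPP}. The source $h\ge0$ is only a tool. For $k\in\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$, let
\[
\hat a_k=|V|^{-1/2}\sum_xe^{-ikx}a_x,\qquad \varepsilon(k)=\frac{2J}z\sum_{i=1}^d(1-\cos k_i).
\]

By the Perron--Frobenius theorem, $H$ has a unique normalized positive ground state $\Psi_N$ with $N$ particles. We denote its energy by $E(N)$. It is standard that $E(N)/|V|$ converges to a convex function $e(\rho)$ as $L\to\infty$ and $N/|V|\to\rho$.

\begin{definition}[Mott density]
We call $\rho_0>0$ a Mott density if the one-sided derivatives $\mu_\pm=e'(\rho_0\pm)$ satisfy $\mu_-<\mu_+$.
\end{definition}

In other words, the density equals $\rho_0$ for all $\mu\in(\mu_-,\mu_+)$. This interval is the section of a Mott lobe at the given $J$ and $U$.

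\subsection{Main results}

\begin{theorem}[Condensation of the doped Mott insulator]\label{th:main}
Let $d\ge3$ and $J,U>0$, and let $\rho_0$ be a Mott density. There are $c,C>0$ and, for every $\kappa\in(0,\frac1{50}]$, a number $\delta_\kappa>0$ with the following property. Let $\sigma=\pm$, $0<\delta<\delta_\kappa$ and $N/|V|\to\rho=\rho_0+\sigma\delta$. Then, for all large $L$,
\begin{align}
&c\,\delta\le\frac{\av{\Psi_N,\hat a_0^*\hat a_0\Psi_N}}{|V|}\le C\delta,\label{eq:BEC}\\
&\av{\Psi_N,\hat a_k^*\hat a_k\Psi_N}\le\frac{\delta^{-\kappa}}{|k|}\qquad\text{for all }k\ne0.\label{eq:nk}
\end{align}
Moreover, both one-sided derivatives of $e$ at $\rho$ satisfy
\begin{equation}\label{eq:eos}
0\le\sigma\big(e'(\rho)-\mu_\sigma\big)\le\delta^{1-\kappa}.
\end{equation}
\end{theorem}

The proof is completed in Section~\ref{ssec:main}. The next result describes the other side of the transition and shows that Mott densities exist.

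\begin{theorem}[Mott phase]\label{th:mott}
Let $d\ge1$ and $J,U>0$.
\begin{itemize}
\item[(a)] Let $\rho_0$ be a Mott density and $\mu_0\in(\mu_-,\mu_+)$. There are $c,C>0$ such that, for large $L$, the operator $H_{\mu_0,0}$ has a unique ground state $\Psi_{N_0}$, and
\[
E(N_0\pm1)-E(N_0)\mp\mu_0\ge c,\qquad \av{\Psi_{N_0},a_x^*a_y\Psi_{N_0}}\le Ce^{-c|x-y|}.
\]
\item[(b)] Let $n\ge1$ be an integer. If $U(n-1)<\mu-J<Un$ and
\begin{equation}\label{eq:lobe}
\frac{J(n+1)}{Un+J-\mu}+\frac{Jn}{\mu-J-U(n-1)}<1,
\end{equation}
then $n$ is a Mott density and $\mu\in(\mu_-,\mu_+)$.
\end{itemize}
\end{theorem}

\begin{remark}
Condition \eqref{eq:lobe} describes the lobes of mean-field theory \cite{FWGF}, drawn in \cite[Figure~1]{FPP}. It holds for some $\mu$ exactly when $J/U<(\sqrt{n+1}-\sqrt n)^2$. In this range, and already for $d=3$, the ground state is therefore an insulator at density $n$ and a condensate at all other densities close to $n$. Theorem~\ref{th:main} also covers the part of the true lobes that lies beyond the mean-field lobes.
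\end{remark}

\begin{remark}
By \eqref{eq:nk}, the momentum distribution of any infinite-volume limit of $\Psi_N$ is the sum of an atom at $k=0$ and an integrable function. Hence $\av{a_x^*a_y}$ converges, as $|x-y|\to\infty$, to a number between $c\delta$ and $C\delta$. The order parameter is thus of the order $\delta^{1/2}$ predicted in \cite{FWGF}.

Some parts of the picture of \cite{FWGF} are not proved here. One expects $e'(\rho)-\mu_\sigma$ to be of order $\delta$, and \eqref{eq:eos} gives only the upper bound, up to the loss $\kappa$. We do not treat $d=2$, the tips of the lobes, or densities far from a Mott density.
\end{remark}

To state the infrared bound, we need some notation. For $h>0$, the operator $H_{\mu,h}$ has a unique positive ground state, with expectation $\av\cdot$. Let $\Ht\ge0$ be $H_{\mu,h}$ minus its ground state energy. We define $m=\av{a_x}$, $M=\av{\hat a_0^*\hat a_0}/|V|\ge m^2$, and
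\begin{equation}\label{eq:G}
G(x,t)=\begin{cases}\av{a_xe^{-t\Ht}a_0^*}&t\ge0,\\ \av{a_0^*e^{t\Ht}a_x}&t<0,\end{cases}
\qquad \hG(k,t)=\sum_xe^{-ikx}G(x,t).
\end{equation}
Then $0\le G\le\av{\N_x}+1$, and $\hG(k,\pm t)$ is non-negative, even in $k$, and non-increasing in $t>0$.

\begin{definition}[Doped states]\label{def:doped}
Fix a Mott density $\rho_0$, let $\mu_0=(\mu_-+\mu_+)/2$, and let $N_0$ be as in Theorem~\ref{th:mott}. The ground state of $H_{\mu,h}$ is called $\delta$-doped, with sign $\sigma$, if
\[
\av\N=N_0+\sigma\delta|V|,\qquad 0<h\le1,\qquad hm\le\delta^2.
\]
\end{definition}

\begin{theorem}[Infrared bound]\label{th:IR}
Let $\kappa\in(0,\frac1{50}]$, let $\delta$ be sufficiently small, and let $L\ge\delta^{-3}$. Every $\delta$-doped state satisfies
\begin{equation}\label{eq:IR}
\frac{\hG(0,\mp t)}{|V|}\,\hG(k,\pm t)\le\frac{\delta^{1-\kappa}}{t\,\varepsilon(k)}\qquad\text{for all }k\ne0,\ t\ge\delta^{-\kappa}.
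\end{equation}
\end{theorem}

The paper is organized as follows. Section~\ref{sec:two} introduces the monomer--dimer representation and the switching identities. Section~\ref{sec:mott} contains the proof of Theorem~\ref{th:mott}. In Section~\ref{sec:cond}, we couple doped states to the insulator and deduce Theorem~\ref{th:main} from Theorem~\ref{th:IR}. The latter is proven in Section~\ref{sec:IR}, which uses only Section~\ref{ssec:strands} from Section~\ref{sec:cond}.

\section{Two copies of the model}\label{sec:two}

\subsection{Convexity and the choice of the chemical potential}

We start with an application of Ginibre's duplicate variables \cite{Gin}.

\begin{proposition}[Strict convexity]\label{prop:convex}
For $N\ge1$, we have $E(N+1)+E(N-1)>2E(N)$.
\end{proposition}

\begin{proof}
Consider $H\otimes1+1\otimes H$ on the vectors with $2N$ particles in total that are symmetric under exchange of the two copies. Write the annihilation operators of the copies as $(a_{+,x}\pm ia_{-,x})/\sqrt2$. Symmetry means that the number of particles of species $-$ is even. The hopping acts on each species separately. The off-diagonal part of the interaction is
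\[
-\frac U4\sum_x\big(a_{+,x}^{*2}a_{-,x}^2+a_{-,x}^{*2}a_{+,x}^2\big).
\]
In the occupation basis of the new species, the Hamiltonian is therefore irreducible and has non-positive off-diagonal entries. Its ground state is unique and strictly positive. In particular, it is not orthogonal to $(a_{+,0}^{*2}+a_{-,0}^{*2})^N|0\rangle$, which has $N$ particles in each copy. Its energy is thus at least $2E(N)$, so it equals $\Psi_N\otimes\Psi_N$. The symmetrization of $\Psi_{N+1}\otimes\Psi_{N-1}$ must have strictly larger energy.
\end{proof}

\begin{proposition}[Removing the source]\label{prop:source}
Let $N\ge1$ and $0<h\le1$. There is a unique $\mu(h)$ for which $\av\N=N$. It is continuous in $h$, and it is bounded uniformly in $L$ and $h$ if $N/|V|$ stays in a compact subset of $(0,\infty)$. If $N$ is an integer and $h\to0$ at fixed $L$, the ground state converges to $\Psi_N$ in the form norm of $\N$, and $\Psi_N$ is a ground state of $H_{\mu,0}$ for each accumulation point $\mu$ of $\mu(h)$.
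\end{proposition}

\begin{proof}
The ground state is analytic in $(\mu,h)$ and is not an eigenvector of $\N$. Hence $\rho=\av\N/|V|$ satisfies $\partial_\mu\rho>0$ by second-order perturbation theory. Comparing with the state that has $j$ particles on each site, we get
\[
\frac U2\rho(\rho-1)-\mu\rho-2\sqrt\rho\le(J-\mu)j+\frac U2j^2 .
\]
The choice $j=0$ shows that $\rho$ is locally bounded in $\mu$ and tends to $0$ as $\mu\to-\infty$. Large $j$ shows that $\rho\to\infty$ as $\mu\to\infty$. Both statements are uniform in $L$ and $h$, which proves the first claims.

At fixed $L$, the energy bounds $\av{\N^2}$, so the ground states are precompact in the form norm of $\N$. A limit as $h\to0$ is a ground state of $H_{\mu,0}$ with mean particle number $N$. By Proposition~\ref{prop:convex}, it involves at most two adjacent particle numbers. Hence it is $\Psi_N$.
\end{proof}

We will also use the identity $\av{\hat a_k\Ht\hat a_k^*}+\av{\hat a_k^*\Ht\hat a_k}=\av{[\hat a_k,[\Ht,\hat a_k^*]]}=\varepsilon(k)-\mu+2U\av{\N_x}$. For bounded $\mu$ and $t>0$, it gives
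\begin{equation}\label{eq:double}
\av{\hat a_k^*\Ht\hat a_k}\le C,\qquad \av{\hat a_k^*\hat a_k}-Ct\le\hG(k,\pm t)\le\av{\hat a_k^*\hat a_k}+1.
\end{equation}

\subsection{Monomer--dimer representation}

Fix integers $N_0\ge0$ and $K\gg1$, and $\beta>0$. Let $\tau=1/(KU)$ and
\[
\mathsf p(x,x)=e^{\tau\mu}(1-\tau J),\qquad \mathsf p(x,y)=e^{\tau\mu}\,\tau J/z\quad\text{for }x\sim y.
\]
We construct a weighted bipartite graph as follows.
\begin{itemize}
\item Each point $(x,t)\in V\times(\tau\mathbb Z\cap[-\beta,\beta])$ carries $K$ \emph{slots}. A slot consists of a black and a white vertex, joined by an edge of weight $1$.
\item Each white vertex at $(x,t)$ is joined to each black vertex at $(y,t+\tau)$, for $y=x$ or $y\sim x$, by an edge of weight $\mathsf p(x,y)/K$. We call these edges \emph{bonds}. A bond is \emph{vertical} if $y=x$, and a \emph{jump} otherwise. We denote its white end, black end and weight by $b^\circ$, $b^\bullet$ and $w_b$.
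\item There are $N_0$ extra white vertices joined to all black vertices of the first layer, and $N_0$ extra black vertices joined to all white vertices of the last layer, by edges of weight $1/K$.
\end{itemize}
For a set $A$ of slot vertices, let $\Omega(A)$ be the set of matchings of the graph with $A$ removed that cover the extra vertices. Uncovered vertices outside $A$ are called \emph{monomers}. The weight of a matching is the product of its edge weights, times $\tau h/\sqrt K$ for each monomer. Let $\av A_h$ be the total weight of $\Omega(A)$ divided by that of $\Omega=\Omega(\emptyset)$, and let $\Prob_h$ be the resulting probability measure on $\Omega$. For $h=0$, there are no monomers.

We denote by $\Gamma$ the function \eqref{eq:G} for the state $\Psi_{N_0}$, with $\Ht$ replaced by $H_{\mu,0}-E(N_0)+\mu N_0$. It depends on $\mu$ only through a factor $e^{\mu t}$.

\begin{proposition}[Continuous time limit]\label{prop:limit}
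Fix $L$ and $h>0$, and let first $K\to\infty$ and then $\beta\to\infty$. If $u$ runs over the white vertices at $X$ and $v$ over the black vertices at $Y$, then, locally uniformly in $X$ and $Y$,
\[
\frac1K\sum_{u,v}\av{u,v}_h-G(X-Y)\to0,\qquad \frac1K\sum_{u,v}\av{u,v}_0-\Gamma(X-Y)\to0,
\]
and both $K^{-1/2}\sum_u\av u_h$ and $K^{-1/2}\sum_v\av v_h$ tend to $m$. Under $\Prob_h$, the number of bonds leaving $(x,t)$ converges in law and in mean value to $\N_x$ in the ground state of $H_{\mu,h}$.
\end{proposition}

\begin{proof}
Call a slot occupied if its own edge is not used, and represent $n_x$ occupied slots at $x$ by $\prod_x(a_x^*)^{n_x}|0\rangle$. A slot becomes occupied through an incoming bond or a black monomer. Its particle leaves through an outgoing bond or a white monomer. There are $K^nW(n)$ ways to place $n$ labelled particles in distinct slots, where
\[
W(n)=\prod_{i=0}^{n-1}\Big(1-\frac iK\Big)=1-\tau\frac U2n(n-1)+O_n(\tau^2).
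\]
Thus the bonds act as the second quantization of the matrix $\mathsf p$. After the substitution $a^*\to K^{-1/2}a^*$, $a\to K^{1/2}a$, which only changes the normalization, a layer acts as
\[
\prod_xe^{\tau ha_x}\,W(\N_x)\,e^{\tau ha_x^*}.
\]
Removing a white or a black vertex, and summing over its slot, inserts $\sqrt Ka_x$ or $\sqrt Ka_x^*$, respectively. The extra vertices produce the vector $(\sum_xa_x^*)^{N_0}|0\rangle$ at both ends.

At each order in $h$, the particle number is bounded, and the product of these operators converges to the corresponding term of the Dyson series for $e^{-2\beta H_{\mu,h}}$ with insertions. All terms are positive. Replacing $W$ by $1$ bounds the term with $j$ black monomers by $C^{j+1}/j!$, uniformly in $K$. We can therefore sum the series. Finally, the boundary vector overlaps with the ground state of $H_{\mu,h}$ and with $\Psi_{N_0}$, and the limit $\beta\to\infty$ selects these states for $h>0$ and $h=0$, respectively.
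\end{proof}

The combinatorial arguments below take place on the finite graph. Estimates involving $G$, $\Gamma$ or $m$ are understood for the upper limit in the sense of Proposition~\ref{prop:limit}. Each of them concerns a bounded time interval.

Sets $S$ of bonds always contain either all or none of the $K^2$ bonds between two given points. We give such a bundle the mass $\mathsf p(x,y)$, and write $\int_S$ for the sum against this mass and $|S|$ for the total mass. In the limit, a layer of vertical bonds gives a sum over $V$, and the jumps from $x$ to $y$ give $\frac Jz\,dt$. The expected number of monomers per site and unit time is $2hm$.

For a space-time box $Q$, let $|Q|$ be its volume and $\partial Q$ the set of bonds with exactly one end in $Q$. A \emph{cell} is a box $\{x\}\times[j,j+1)$ with $j\in\mathbb Z$. Its boundary has bounded mass.

\subsection{Switching}

For two matchings $\omega_1,\omega_2$, the components of the symmetric difference $\omega_1\sd\omega_2$ are alternating cycles and paths. A path ends at removed vertices or at monomers. A vertex that is removed in one copy and is a monomer in the other counts as a path of length zero. We orient the edges of $\omega_1$ from white to black and those of $\omega_2$ from black to white. Then every component is consistently oriented, bonds of $\omega_1$ point forward in time, and bonds of $\omega_2$ point backward. For distinct bonds, $b\prec b'$ means that an oriented segment of a component leads from $b$ to $b'$.

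\emph{Switching} a path means exchanging its edges between the two matchings. This transfers the removed vertices or monomers at its ends to the other copy, and it preserves the product of the edge weights.

\begin{proposition}[Switching identities]\label{prop:switch}
\leavevmode
\begin{itemize}
\item[(i)] For $u\in A$, we have $\av A_h\le\av u_h\av{A\setminus u}_h+\sum_v\av{u,v}_h\av{A\setminus\{u,v\}}_h$, where $v\in A$ has the colour opposite to that of $u$.
\item[(ii)] For $h_1,h_2\in\{0,h\}$,
\[
\Prob_{h_1}\otimes\Prob_{h_2}(b\prec b')\le4w_bw_{b'}\av{b^\circ,b'^\bullet}_{h_1}\av{b'^\circ,b^\bullet}_{h_2}.
\]
\item[(iii)] For bonds $b,b'$ without a common vertex, under $\Prob=\Prob_h\otimes\Prob_h$,
\begin{multline}\label{eq:identity}
2\,\Prob(b,b'\text{ lie on the same component})+\Prob(b,b'\text{ lie on two distinct paths})\\
=4w_bw_{b'}\av{b^\circ,b'^\bullet}_h\av{b'^\circ,b^\bullet}_h .
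\end{multline}
\item[(iv)] Let $h=0$, let $u$ be white and $v$ black. Sample $\omega_1\in\Omega(u,v)$ and $\omega_2\in\Omega$ independently according to their weights, and let $\pi$ be the path joining $u$ and $v$. Then $\omega_1\sd\pi$ has law $\Prob_0$, and
\[
\Prob(b\in\pi)\le2w_b\,\frac{\av{u,b^\bullet}_0\av{b^\circ,v}_0}{\av{u,v}_0}.
\]
\item[(v)] Let $(\omega_1,\omega_2)$ have law $\Prob_h\otimes\Prob_0$, and let $\Sigma$ be the union of all paths of $\omega_1\sd\omega_2$. Then $\omega_1\sd\Sigma$ has law $\Prob_0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) In a pair from $\Omega(A)\times\Omega$, the path from $u$ ends at a monomer or at some $v\in A$ of the opposite colour. Switching it is injective, and the image lies in $\Omega(A\setminus u)\times\Omega(u)$ or in $\Omega(A\setminus\{u,v\})\times\Omega(u,v)$.

(ii) Delete $b$ and $b'$, and switch the segment from the head of $b$ to the tail of $b'$. Whichever matchings contained $b$ and $b'$, the result lies in $\Omega(b^\circ,b'^\bullet)\times\Omega(b'^\circ,b^\bullet)$. The map is injective in each of the four cases, and it moves no monomer.

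(iii) Consider the superposition of a pair in $\Omega(b^\circ,b'^\bullet)\times\Omega(b'^\circ,b^\bullet)$, forgetting to which copy each edge and monomer belongs. To recover the pair, there are two choices on each component without a removed vertex, and one choice on the others. By parity, two removed vertices can be joined if and only if they have opposite colours and belong to the same copy, or have equal colours and belong to different copies. Hence exactly those superpositions occur in which no path joins $b^\circ$ to $b^\bullet$, or $b'^\circ$ to $b'^\bullet$.

Now add the edges $b$ and $b'$. This is a bijection onto the superpositions of pairs in $\Omega\times\Omega$ in which $b,b'$ lie on the same component or on two distinct paths. The components containing $b$ and $b'$ can be distributed between the copies in two ways in the first case, and in four ways in the second. This proves \eqref{eq:identity}.

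(iv) Switching $\pi$ is a weight-preserving bijection from $\Omega(u,v)\times\Omega$ to $\Omega\times\Omega(u,v)$, which gives the law of $\omega_1\sd\pi$. If $b\in\pi$, delete $b$ and switch the segment between $u$ and $b$. The result lies in $\Omega(b^\circ,v)\times\Omega(u,b^\bullet)$, and it has at most two preimages.

(v) The map $(\omega_1,\omega_2)\mapsto(\omega_2\sd\Sigma,\omega_1\sd\Sigma)$ is an involution that keeps all monomers in the first copy. It therefore preserves $\Prob_h\otimes\Prob_0$.
\end{proof}

\begin{proposition}[A priori bounds]\label{prop:apriori}
Let $0<h\le1$ and let $\mu$ be bounded. If $n_S$ is the number of bonds of a matching in $S$, then for all $q\in\mathbb N$ and all boxes $Q$,
\begin{equation}\label{eq:moments}
\Exp_h\,n_S^q\le C_q(1+|S|)^q,\qquad \av{\N_x^q}\le C_q,
\end{equation}
and
\begin{equation}\label{eq:chi}
\int_QG\le\frac mh+m^2|Q| .
\end{equation}
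\end{proposition}

\begin{proof}
The probability that $q$ given disjoint bonds are present is the product of their weights times $\av A_h$, where $A$ is the set of their ends. We iterate Proposition~\ref{prop:switch}(i) and sum over slots. Since $G$ and $m$ are bounded, the $q$-th factorial moment of $n_S$ is at most $C_q|S|^q$. This gives the first bound, and the second follows by Fatou's lemma.

For \eqref{eq:chi}, consider pairs in $\Omega(u,v)\times\Omega$. Those in which $u$ is not joined to $v$ contribute at most $\av u_h\av v_h$ to $\av{u,v}_h$. In the others, we regard $v$ as a monomer of the first copy. This gives a pair in $\Omega(u)\times\Omega$, from which $v$ is recovered as the end of the path from $u$. Thus $\frac{\tau h}{\sqrt K}\sum_v(\av{u,v}_h-\av u_h\av v_h)_+\le\av u_h$. We conclude by summing over the slots of $u$.
\end{proof}

\section{The Mott phase}\label{sec:mott}

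\subsection{Response to the source}

Let $P_L(\mu,h)=-|V|^{-1}\inf\operatorname{spec}H_{\mu,h}$ and $f_L(\mu,h)=P_L(\mu,h)-P_L(\mu,0)$.

\begin{proposition}[Finite susceptibility]\label{prop:KO}
Let $\rho_0$ be a Mott density and $\mu_0\in(\mu_-,\mu_+)$. Then $\limsup_{L\to\infty}f_L(\mu_0,h)\le C_0h^2$ for all $0<h\le1$.
\end{proposition}

\begin{proof}
The function $P_L$ is convex, it is even in $h$, and $\partial_hP_L=2m$. Hence $0\le f_L\le2hm$. For $Y=i\sum_x(a_x-a_x^*)$, we have $|\av{[\N,Y]}|=2m|V|$ and $\av{Y\Ht Y}=\frac12\av{[Y,[\Ht,Y]]}\le C|V|$. With $\N'=\N-\av\N$, the Cauchy--Schwarz inequality gives
\[
m^2|V|^2\le\av{\N'\Ht^{-1}\N'}\av{Y\Ht Y}\le C|V|^2\,\partial_\mu^2P_L .
\]
Fix $h$ and pass to a subsequence along which $f_L(\cdot,h)$ converges locally uniformly to a function $f$. The limit of $P_L(\cdot,0)$ is affine on $[\mu_-,\mu_+]$. On this interval we thus have $f''\ge c_1f^2/h^2$ in the sense of distributions, for some $c_1>0$. Following Keller and Osserman \cite{Kel,Oss}, we compare $f$ with
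\[
g(\mu)=\frac{6h^2}{c_1}\Big(\frac1{(\mu-\mu_-)^2}+\frac1{(\mu_+-\mu)^2}\Big),\qquad g''\le\frac{c_1g^2}{h^2}.
\]
On a component of $\{f>g\}$, the function $f-g$ would be positive and convex and would vanish at both ends. Hence $f\le g$.
\end{proof}

\subsection{Exponential decay}

We use an inequality of Simon--Lieb type \cite{Sim,Lieb}. It compares the model at $h=0$ with a second model, whose quantities we denote by $G'$, $m'$ and $h'$. The second model is either
\begin{itemize}
\item[(A)] the same graph with a source $h'>0$, or
\item[(B)] the column above a single site $x$, with its vertical bonds only, with $n$ in place of $N_0$, and with $h'=0$.
\end{itemize}

\begin{proposition}[Simon--Lieb inequality]\label{prop:SL}
Let $Q$ be a box that contains $X$ but not the origin, and lies in the column in case (B). Then
\[
\Gamma(X)\le\theta\sup_{\operatorname{dist}(Y,Q)\le1}\Gamma(Y),\qquad \theta=\int_{\partial Q}G'(X-b^\bullet)+h'm'|Q|,
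\]
where in case (B) only bonds with $b^\bullet$ in the column contribute.
\end{proposition}

\begin{proof}
Let $u$ be white at $X$ and $v$ black at the origin. Take $\omega_1\in\Omega(u,v)$ without monomers, and a matching $\omega_2\in\Omega'$ of the second model. Follow the path from $u$. It leaves white vertices along $\omega_2$ and black vertices along $\omega_1$.

Suppose that it reaches a first bond $b\in\partial Q$. In case (B), $b^\bullet$ lies in the column, since $\omega_2$ has no jumps. We delete $b$ and switch the segment traversed before it. This is an injection into $\Omega(b^\circ,v)\times\Omega'(u,b^\bullet)$, because the end of $b$ that lies in $Q$ determines the copy to which $b$ belonged.

Otherwise the path ends at a white monomer $u'\in Q$ of $\omega_2$. Switching it is an injection into $\Omega(u',v)\times\Omega'(u)$, which removes one monomer. Therefore
\[
\av{u,v}_0\le\sum_{b\in\partial Q}w_b\av{u,b^\bullet}'\av{b^\circ,v}_0+\frac{\tau h'}{\sqrt K}\av u'\sum_{u'\in Q}\av{u',v}_0 .
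\]
Summing over slots proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mott}]
Let $N_0$ minimize $E(N)-\mu N$. Then $\Gamma\le C$. Suppose that $\theta<1$ for the translates $Q=X+Q_0$ of a fixed box, uniformly in $L$. Iterating Proposition~\ref{prop:SL} gives
\begin{equation}\label{eq:decay0}
\Gamma(x,t)\le Ce^{-c|x|-c|t|}.
\end{equation}
The vectors $\hat a_0^*\Psi_{N_0}$ and, if $N_0\ge1$, $\hat a_0\Psi_{N_0}$ overlap with $\Psi_{N_0\pm1}$. The decay in $t$ thus implies $E(N_0\pm1)-E(N_0)\mp\mu\ge c$, and the minimizer is unique by convexity. It remains to find $Q_0$.

(a) Take $\mu=\mu_0$ and use model (A). For fixed $h'\le\frac12$ and large $L$, convexity and Proposition~\ref{prop:KO} give $m'\le f_L(\mu_0,2h')/(2h')\le3C_0h'$. Let $Q_0$ be the cube of radius $r$. By \eqref{eq:chi}, the average of $\theta$ over $r\in[1,R]$, with $R\ge2$, is at most $C/R+Ch'^2R^{d+1}$. This is less than $\frac12$ if we choose first $R$ large and then $h'$ small. Hence $\theta\le\frac12$ for some $r\le R$.

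(b) Use model (B) and $Q_0=\{0\}\times[-r,r]$. Here
\[
G'(t)=(n+1)e^{-t(Un+J-\mu)}\quad(t\ge0),\qquad G'(t)=ne^{t(\mu-J-U(n-1))}\quad(t<0).
\]
Therefore $\theta\le J\int G'+G'(r)+G'(-r)$, which is less than $1$ for large $r$ by \eqref{eq:lobe}. Now decrease $J$ to $0$ with $\mu-J$ fixed. Condition \eqref{eq:lobe} is preserved, so the minimizer $N_0$ stays unique and cannot change. At $J=0$ it equals $n|V|$. Thus $N_0=n|V|$ on an open interval of chemical potentials that contains $\mu$ and does not depend on $L$. This proves (b).
\end{proof}

\section{Condensation}\label{sec:cond}

From now on, $\rho_0$, $\mu_0$ and $N_0$ are as in Definition~\ref{def:doped}. Note that $N_0/|V|\to\rho_0$. We fix $\kappa\in(0,\frac1{50}]$ and set
\[
t_*=\delta^{\kappa-1},\qquad T=\delta^{-\gamma}.
\]
The letter $D$ denotes exponents that depend only on $d$ and may increase from line to line. We choose $\gamma>0$ so small that $T^D\le\delta^{-\kappa/4}$ for the finitely many $D$ that occur. Constants may depend on $d,J,U,\rho_0,\kappa$ and $\gamma$, but not on $\delta$, $h$ or $L$. We always take $\delta$ small and $L\ge\delta^{-3}$. Note that $e^{-cT}$ is smaller than any power of $\delta$.

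\subsection{Strands}\label{ssec:strands}

We call the paths that form $\Sigma$ in Proposition~\ref{prop:switch}(v) \emph{strands}. They play the role of world lines of the added particles or holes. In what follows, $G$ and $\Gamma$ are taken at the same chemical potential $\mu$, which is bounded by Proposition~\ref{prop:source}.

\begin{proposition}[Strand inequality]\label{prop:strand}
If $h>0$ and $\av\N=N_0+\sigma\delta|V|$, with any $\delta>0$, then for $t\ge1$,
\begin{equation}\label{eq:strand}
\delta\le2hmt+4\sum_x\Gamma(x,\sigma t)G(-x,-\sigma t)=2hmt+\frac4{|V|}\sum_k\hGa(k,\sigma t)\hG(k,-\sigma t).
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma=+$. The other case is obtained by reversing the direction of time. Count the bonds of $\omega_1\sd\omega_2$ at time $0$ with the sign of their orientation. The total has expectation $\delta|V|$. A cycle contributes $0$. A strand contributes at most $1$, with equality only if it starts before time $0$ and ends after it. Such a strand either ends at a monomer in $V\times[0,t]$, or contains bonds $b\prec b'$ at times $0$ and $t$. We bound the number of these pairs by Proposition~\ref{prop:switch}(ii).
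\end{proof}

Let $\mu_\sigma^L=\sigma(E(N_0+\sigma1)-E(N_0))$ and $\eta=\sigma(\mu-\mu_\sigma^L)$. By the spectral theorem,
\begin{equation}\label{eq:mono}
t\mapsto e^{-\eta t}\,\hGa(k,\sigma t)\quad\text{is non-negative, non-increasing and at most $C$ for }t>0.
\end{equation}

\begin{proposition}[Mott propagator]\label{prop:Gamma}
For $t>0$,
\begin{equation}\label{eq:Z}
\tfrac12e^{\eta t}\le\hGa(0,\sigma t)\le Ce^{\eta t},\qquad \hGa(0,-\sigma t)\le Ce^{-\eta t-ct}.
\end{equation}
In a $\delta$-doped state, $\eta t_*\ge-2\log(1/\delta)$. In such a state, and also for $\eta=0$,
\begin{equation}\label{eq:decay}
\Gamma(x,-\sigma t)\le Ce^{-c|x|-ct},\qquad\Gamma(x,\sigma t)\le Ce^{-c|x|+Ct}\qquad(t\ge0).
\end{equation}
\end{proposition}

\begin{proof}
The upper bounds in \eqref{eq:Z} follow from the spectral theorem and Theorem~\ref{th:mott}(a). The lower bound holds with the constant $Z=|\av{\Psi_{N_0+\sigma1},(\hat a_0+\hat a_0^*)\Psi_{N_0}}|^2$. To estimate $Z$, apply \eqref{eq:strand} with $\delta=1/|V|$, and let $h\to0$ using Proposition~\ref{prop:source}. Then let $t\to\infty$. Only the ground states of the two sectors survive, and they have momentum zero. We obtain $1\le4Z^2$.

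In a $\delta$-doped state, $2hmt_*\le\delta/2$. Thus \eqref{eq:strand} and $G\le C$ give $\delta\le Ce^{\eta t_*}$, which proves the bound on $\eta$. It follows that $\sigma(\mu-\mu_0)\ge c+\eta\ge0$. Now \eqref{eq:decay} is \eqref{eq:decay0}, multiplied by the factor $e^{(\mu-\mu_0)t}$.
\end{proof}

\begin{proposition}[Strands are dilute]\label{prop:dilute}
In a $\delta$-doped state, $\Sigma$ meets a given cell with probability at most $\delta T^D$.
\end{proposition}

\begin{proof}
Again let $\sigma=+$, and consider the cells $\{x\}\times[0,1)$. Other times are treated in the same way. Let $Q_x=\{y:|y-x|\le T^2\}\times[-T,T]$. We call $x$ regular if
\begin{itemize}
\item $Q_x$ contains no monomer,
\item no oriented segment leads from the cell to the bottom or the sides of $Q_x$,
\item no oriented segment leads from the top or the sides of $Q_x$ to the cell.
\end{itemize}
We apply Proposition~\ref{prop:switch}(ii) to the boundaries of the cell and of $Q_x$, and use $G\le C$ and \eqref{eq:decay}. This shows that $x$ is irregular with probability at most $T^D(\delta^2+e^{-cT})$.

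Cut $\Sigma$ into maximal segments inside the slab $V\times[-T,T]$. If $x$ is regular and $\Sigma$ meets its cell, then one of these segments crosses the slab upwards, starting within distance $T^2$ of $x$. Each upward crossing accounts for at most $(2T^2+1)^d$ such sites.

It remains to count upward crossings. Each segment contributes $0$ or $\pm1$ to the signed number of bonds at time $0$. An upward crossing contributes $1$. A segment that contributes $-1$ has a monomer as an end or crosses the slab downwards. By Proposition~\ref{prop:switch}(ii) and \eqref{eq:decay}, the expected number of downward crossings is at most $C|V|e^{-cT}$. Hence the expected number of upward crossings is at most
\[
|V|\big(\delta+4T\delta^2+Ce^{-cT}\big)\le2\delta|V| .
\]
The claim follows by translation invariance in $x$.
\end{proof}

We call a component \emph{long} if it is a path, or a cycle of space-time diameter larger than $T$.

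\begin{proposition}[Long components are rare]\label{prop:long}
The probability that a given cell meets a long component is at most $T^De^{-cT}$ under $\Prob_0\otimes\Prob_0$. In a $\delta$-doped state, it is at most $\delta T^D$ under $\Prob_h\otimes\Prob_h$.
\end{proposition}

\begin{proof}
A long cycle through the cell crosses the boundary of the cell and that of the surrounding cube of radius $T/3$. The product $\Gamma(X)\Gamma(-X)$ does not depend on $\mu$. The first bound thus follows from Proposition~\ref{prop:switch}(ii) and \eqref{eq:decay0}.

For the second, apply Proposition~\ref{prop:switch}(v) independently to the two copies. This gives $\omega_i=\omega_i'\sd\Sigma_i$, where $(\omega_1',\omega_2')$ has law $\Prob_0\otimes\Prob_0$. Except with probability $\delta T^D$, neither $\Sigma_1$ nor $\Sigma_2$ meets the cube of radius $2T$ around the cell. Then this cube contains no monomer, and $\omega_1\sd\omega_2$ agrees with $\omega_1'\sd\omega_2'$ in it. A long component of the former through the cell then yields a long cycle of the latter.
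\end{proof}

\subsection{Comparison with the insulator}

An additional particle or hole should propagate as in the insulator until it meets a strand, which takes a time of order $1/\delta$. We now make this precise.

\begin{proposition}[Comparison of propagators]\label{prop:compare}
In a $\delta$-doped state, for $1\le t\le\delta^{\kappa/2-1}$,
\begin{align}
\sum_x\big(\Gamma(x,\sigma t)-G(x,\sigma t)\big)_+&\le t\delta T^D\,\hGa(0,\sigma t),\label{eq:compare}\\
\frac h2\int_1^t\hGa(0,\sigma s)\,ds&\le m.\label{eq:mlower}
\end{align}
Moreover,
\begin{equation}\label{eq:eta}
\eta\le C\delta^{1-\kappa/2}\log(1/\delta)\le1/t_* .
\end{equation}
\end{proposition}

\begin{proof}
Choose a black vertex $v$ at the origin, a white vertex $u$ at time $\sigma t$, and $\omega_1\in\Omega(u,v)$ without monomers, with probability proportional to the weight of $\omega_1$. Let $\omega_2$ be independent with law $\Prob_h$. We claim that
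\begin{equation}\label{eq:joined}
\Prob(u\text{ is not joined to }v\text{ in }\omega_1\sd\omega_2)\le t\delta T^D\le\tfrac12 .
\end{equation}
By Proposition~\ref{prop:switch}(iv) and (v), we can write $\omega_1=\omega_1'\sd\pi$ and $\omega_2=\omega_2'\sd\Sigma$. Here $(\omega_1',\pi)$ is independent of $(\omega_2',\Sigma)$, and both $\omega_i'$ have law $\Prob_0$.

\step{The size of $\pi$}
The law of $\pi$ does not depend on $\mu$, so we may compute it with $\eta=0$. By Proposition~\ref{prop:switch}(iv) and \eqref{eq:Z}, the expected number of bonds of $\pi$ in a set $S$ is at most
\[
4\int_S\hGa(0,\sigma t-s)\,\Gamma(y,s),
\]
where $(y,s)$ is the position of $b^\circ$. Let $Q$ be the box $|y|\le\delta^{-2}$, $-T\le\sigma s\le t+T$. Taking $S=\partial Q$ and using \eqref{eq:Z} and \eqref{eq:decay}, we see that $\pi$ leaves $Q$ with probability at most $Ce^{-cT}$. Taking for $S$ the boundaries of the cells in $Q$, we see that $\pi$ visits on average at most $C(t+T)$ of these cells.

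\step{Proof of \eqref{eq:joined}}
By independence and Proposition~\ref{prop:dilute}, $\Sigma$ comes within distance $T$ of $\pi\cap Q$ with probability at most $t\delta T^D$. By Proposition~\ref{prop:long}, a long cycle of $\omega_1'\sd\omega_2'$ meets $Q$ with probability at most $|Q|T^De^{-cT}$.

Suppose that neither event occurs and that $\pi\subset Q$. Let $\mathcal C$ be the union of $\pi$ and all cycles of $\omega_1'\sd\omega_2'$ that share a vertex with it. Then $\mathcal C$ and $\Sigma$ have no common vertex. Since
\[
\omega_1\sd\omega_2=(\omega_1'\sd\omega_2')\sd\pi\sd\Sigma,
\]
every edge of $\omega_1\sd\omega_2$ at a vertex of $\mathcal C$ belongs to $\mathcal C$. All monomers lie on $\Sigma$. Thus the path from $u$ stays in $\mathcal C$ and must end at $v$.

\step{Conclusion}
If $u$ and $v$ are joined, switching their path gives a pair in $\Omega\times\Omega(u,v)$ with monomers only in the second copy. Hence
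\[
\av{u,v}_0\,\Prob(u\text{ is joined to }v\mid u,v)\le\av{u,v}_h ,
\]
and \eqref{eq:compare} follows from \eqref{eq:joined}. We can also regard $u$ as a monomer of the second copy after switching. It is then recovered as the end of the path from $v$, so that
\[
\frac{\tau h}{\sqrt K}\sum_u\av{u,v}_0\,\Prob(u\text{ is joined to }v\mid u,v)\le\av v_h ,
\]
where the sum runs over all times. This gives \eqref{eq:mlower}.

Finally, let $t=\delta^{\kappa/2-1}$. By \eqref{eq:Z} and \eqref{eq:decay} at $\eta=0$, the sites with $|x|>\delta^{-2}$ carry at most a quarter of $\hGa(0,\sigma t)$. This fraction does not depend on $\mu$. Hence \eqref{eq:Z} and \eqref{eq:compare} give
\[
\tfrac18e^{\eta t}\le\tfrac14\hGa(0,\sigma t)\le\sum_{|x|\le\delta^{-2}}G(x,\sigma t)\le C\delta^{-2d},
\]
which is \eqref{eq:eta}.
\end{proof}

\subsection{Proof of the main theorem}\label{ssec:main}

\begin{proof}[Proof of Theorem~\ref{th:main}]
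We redefine $\delta$ as $|N-N_0|/|V|$, which converges to $|\rho-\rho_0|$, and take $L$ large. For \eqref{eq:BEC}, we fix $\kappa=\frac1{50}$. Consider the ground states of $H_{\mu(h),h}$ from Proposition~\ref{prop:source}, for $0<h\le\delta^{3/2}$. Since $m^2\le M$, such a state is $\delta$-doped whenever $M\le\delta$. We show that $M$ is not too small at $h=\delta^{3/2}$, and that it cannot cross a forbidden interval as $h$ decreases.

\step{The starting point}
Let $h=\delta^{3/2}$ and suppose that $M\le\delta$. We apply \eqref{eq:mlower} with $t=t_*/(2\log(1/\delta))$. By Proposition~\ref{prop:Gamma}, the integrand is bounded below by a positive constant. Hence $m\ge cht$, and therefore
\begin{equation}\label{eq:start}
M\ge\delta^{1+3\kappa}\qquad\text{at }h=\delta^{3/2}.
\end{equation}
This holds trivially if $M>\delta$.

\step{The forbidden interval}
Let $0<h\le\delta^{3/2}$ and suppose that $\delta^{1+3\kappa}\le M\le\delta$. By \eqref{eq:double}, we have $\hG(0,\pm t)\ge M|V|/2$ for $t\le t_*$. Theorem~\ref{th:IR} then gives
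\begin{equation}\label{eq:IR2}
\hG(k,\pm t)\le\frac{2\delta^{-4\kappa}}{t\,\varepsilon(k)}\qquad(k\ne0,\ \delta^{-\kappa}\le t\le t_*).
\end{equation}
We first use this at $t_1=\delta^{-1/2}$. Since $d\ge3$, summing over $k$ yields $G(0,\sigma t_1)\le C\delta^{1/2-4\kappa}$. By \eqref{eq:compare}, the same bound holds for $\Gamma(0,\sigma t_1)$. With \eqref{eq:mono} and \eqref{eq:eta}, we get
\[
\frac1{|V|}\sum_k\hGa(k,\sigma t_*)\le C\,\Gamma(0,\sigma t_1)\le C\delta^{1/2-4\kappa},\qquad \hGa(k,\sigma t_*)\le C .
\]
We use the second bound for $|k|\le\delta^{1/8}$ and the first for $|k|>\delta^{1/8}$, and obtain
\[
\frac1{|V|}\sum_{k\ne0}\frac{\hGa(k,\sigma t_*)}{\varepsilon(k)}\le C\delta^{(d-2)/8}+C\delta^{1/4-4\kappa}\le C\delta^{1/8}.
\]
Now insert \eqref{eq:IR2} at $t=t_*$ into the strand inequality \eqref{eq:strand}. This gives
\[
\frac\delta2\le C\Big(M+\frac1{|V|}\Big)+C\delta^{1-5\kappa+1/8}.
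\]
The last exponent is $1+\frac1{40}$. Hence $M\ge c\delta$, with some $c\in(0,1)$.

\step{The lower bound}
We have shown that $M$ takes no value in $[\delta^{1+3\kappa},c\delta)$. Since $M$ is continuous in $h$, \eqref{eq:start} implies that $M\ge c\delta$ for all $0<h\le\delta^{3/2}$. Letting $h\to0$ at fixed $L$, we obtain the lower bound in \eqref{eq:BEC} from Proposition~\ref{prop:source}.

\step{The upper bound}
Let now $M$ refer to $\Psi_N$, which is a ground state of $H_{\mu,0}$ for some bounded $\mu$. In particular, $E(N)-\mu_0N\le E(N_0)-\mu_0N_0+C\delta|V|$. We use the trial state of Horsch and von der Linden \cite{HvL},
\[
\Phi=\frac1{\sqrt2}\Big(\Psi_N+\frac{\hat a_0\Psi_N}{\|\hat a_0\Psi_N\|}\Big).
\]
By \eqref{eq:double}, its energy for $H_{\mu_0,0}$ is at most $E(N)-\mu_0N+C$. Moreover, $\av{\Phi,(a_x+a_x^*)\Phi}=\sqrt M$. Hence
\[
h\sqrt M\le f_L(\mu_0,h)+C\delta+C/|V|.
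\]
Proposition~\ref{prop:KO} with $h=|\rho-\rho_0|^{1/2}$ gives $M\le C\delta$.

\step{The remaining claims}
Let $\kappa$ be arbitrary. For small $h$, the ground state of $H_{\mu(h),h}$ is $\delta$-doped and has $M\ge c\delta$. For $k\ne0$, let $t=\delta^{-\kappa/2}/|k|$. Since $t\le\delta^{-\kappa/2}L$, we have $\hG(0,t)\ge c\delta|V|/2$ by \eqref{eq:double}. Theorem~\ref{th:IR}, with $\kappa/3$ in place of $\kappa$, and \eqref{eq:double} give
\[
\av{\hat a_k^*\hat a_k}\le\hG(k,-t)+Ct\le\frac{C\delta^{-\kappa/3}}{t\,\varepsilon(k)}+Ct\le\frac{C\delta^{-\kappa/2}}{|k|}.
\]
Letting $h\to0$ proves \eqref{eq:nk}.

As $h\to0$ and then $L\to\infty$, the accumulation points of $\mu(h)$ are subgradients of $e$ at $\rho$, and those of $\mu_\sigma^L$ lie in $[\mu_-,\mu_+]$. By \eqref{eq:eta}, some subgradient $\mu$ at $\rho$ thus satisfies $\sigma(\mu-\mu_\sigma)\le C\delta^{1-\kappa/2}\log(1/\delta)$. We apply this with $2\delta$ in place of $\delta$, and \eqref{eq:eos} follows by convexity.
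\end{proof}

\section{The infrared bound}\label{sec:IR}

Throughout this section, we consider a $\delta$-doped state and keep the conventions of Section~\ref{sec:cond}.

\subsection{Separation of low energies}

We will need that high energies contribute to $G$ only at short distances. For this we prove a crude Lieb--Robinson bound. The strategy of propagating moments and then truncating is that of \cite{KVS}, see also \cite{LR,EL}. We give the argument because $H_{\mu,h}$ does not conserve the particle number.

\begin{proposition}[Propagation bound]\label{prop:LR}
For $x\ne0$, $|s|\le\ell=|x|^{1/(4d+8)}$ and every $q\in\mathbb N$,
\[
\big|\av{[e^{is\Ht}a_xe^{-is\Ht},a_0^*]}\big|\le C_q|x|^{-q}.
\]
\end{proposition}

\begin{proof}
For $y\in V$, let $\mathcal W=\sum_ue^{-|u-y|/\ell}(\N_u+\ell^2)\ge\N_y+1$. In the occupation basis, a hop between $u$ and $u'$ has amplitude at most $C(\N_u+\N_{u'}+1)$ and changes $\mathcal W$ by at most $Ce^{-|u-y|/\ell}/\ell$. The source at $u$ has amplitude at most $\sqrt{\N_u+1}\le(\N_u+\ell^2)/\ell$ and changes $\mathcal W$ by $e^{-|u-y|/\ell}$. Each change is at most $1$. The Schur test therefore gives
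\[
\pm i[\Ht,\mathcal W^q]\le C_q\,\ell^{-1}\mathcal W^q .
\]
Let $\tilde a_y=a_y1_{\{\N_y\le|x|^{1/2}\}}$, and let $\Phi$ be one of $\Psi$, $\tilde a_0\Psi$, $\tilde a_0^*\Psi$, where $\Psi$ is the ground state. By Grönwall's lemma and \eqref{eq:moments}, for all $y$ and $|s|\le\ell$,
\[
\av{e^{-is\Ht}\Phi,\N_y^q\,e^{-is\Ht}\Phi}\le C_q\ell^{(d+2)q}=C_q|x|^{q/4}.
\]

Let $H'$ be obtained from $\Ht$ by replacing $a$ with $\tilde a$ in all hopping terms that meet the ball of radius $|x|$ around the origin. The difference $\Ht-H'$ consists of $O(|x|^d)$ quadratic terms, each of which vanishes unless an occupation number is at least $|x|^{1/2}-1$. By the moment bound and Duhamel's formula, we may replace $a_0,a_x,\Ht$ in the commutator with $\tilde a_0,\tilde a_x,H'$, with an error $O(|x|^{-q})$ for every $q$.

The hopping terms of $H'$ in the ball have norm at most $C|x|^{1/2}$. We now apply the Lieb--Robinson iteration, in which on-site terms are removed by the interaction picture \cite[Section~2]{NRSS}. Its first $|x|-1$ steps from the origin involve only these hopping terms. We obtain
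\[
\big\|[e^{isH'}\tilde a_xe^{-isH'},\tilde a_0^*]\big\|\le C|x|\,\frac{(C|x|^{1/2}\ell)^{|x|-1}}{(|x|-1)!}\le C_q|x|^{-q}.\qedhere
\]
\end{proof}

Fix a smooth function $0\le\chi\le1$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Define $G^\flat$ as in \eqref{eq:G}, with an additional factor $\chi(T\Ht)$ next to the exponential. Then $G^\flat$ is bounded, and its spatial Fourier transform is non-negative. Let $R=T^{8d+16}$.

\begin{proposition}[Low-energy part]\label{prop:flat}
For $0<|s|\le2T$ and all $x,y\in V$,
\begin{equation}\label{eq:flat}
|G^\flat(x,s)\,G^\flat(y,-s)|\le\delta T^D,\qquad \sum_{|x|\ge R/2}|G(x,s)-G^\flat(x,s)|\le\delta\Big(\frac T{|s|}\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $s>0$. The other case is analogous. By the Cauchy--Schwarz inequality and $\chi(T\lambda)\le e^{4-2T\lambda}$, we have $|G^\flat(x,\pm s)|\le e^4G(0,\pm2T)$. We sum \eqref{eq:identity} over the vertical bonds $b$ at $(0,0)$ and $b'$ at $(0,2T)$. In both events on the left-hand side, $b$ lies on a long component. Hölder's inequality, \eqref{eq:moments} and Proposition~\ref{prop:long} give
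\[
G(0,2T)G(0,-2T)\le C(\delta T^D)^{1-\gamma}.
\]
Since $\delta^{-\gamma}=T$, this proves the first bound.

For the second, write $\phi(\lambda)=e^{-s\lambda}(1-\chi(T\lambda))=\int\check\phi(r)e^{-ir\lambda}dr$. This function vanishes for $\lambda\le0$, so $\phi(-\Ht)=0$. Hence
\[
G(x,s)-G^\flat(x,s)=\av{a_x\phi(\Ht)a_0^*}=\int\check\phi(r)\,\av{[e^{ir\Ht}a_xe^{-ir\Ht},a_0^*]}\,dr .
\]
The $H^{q+1}$ norm of $\phi(\cdot/T)$ is at most $C_q(T/s)^{1/2}$. Therefore $\int(1+|r|/T)^q|\check\phi(r)|\,dr\le C_q(T/s)^{1/2}$. We use Proposition~\ref{prop:LR} for $|r|\le\ell$, and bound the expectation by a constant otherwise. This gives
\[
|G(x,s)-G^\flat(x,s)|\le C_q(T/s)^{1/2}\big(|x|^{-q}+(T/\ell)^q\big).
\]
For $|x|\ge R/2$, we have $T\le C\ell^{1/2}$. It remains to choose $q$ large, depending on $\gamma$ and $d$, and to sum over $x$.
\end{proof}

\subsection{Positivity for the long components}

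\begin{proof}[Proof of Theorem~\ref{th:IR}]
We work under $\Prob_h\otimes\Prob_h$. For a jump $b$ with white end above $x$ and black end above $y$, at a time in $[0,2t]$, let
\[
\alpha_b=\alpha_{xy}=e^{iky}-e^{ikx},
\]
regardless of the copy to which it belongs. For all other edges, let $\alpha_b=0$. Note that $|\alpha_b|^2\le C\varepsilon(k)$. For a component $\lambda$ of $\omega_1\sd\omega_2$, let $\alpha(\lambda)=\sum_{b\in\lambda}\alpha_b$. Our starting point is
\begin{equation}\label{eq:positive}
0\le2\sum_{\text{long cycles}}|\alpha(\lambda)|^2+\sum_{\text{paths}}|\alpha(\lambda)|^2+\Big|\sum_{\text{paths}}\alpha(\lambda)\Big|^2=\sum_{b,b'}\alpha_b\overline{\alpha_{b'}}\,I(b,b').
\end{equation}
Here $I(b,b')$ equals $2$ if the two bonds lie on the same long component, $1$ if they lie on two distinct paths, and $0$ otherwise. We call a pair of jumps \emph{near} if their white ends differ by at most $2T$ in time and at most $R$ in space, and \emph{far} otherwise.

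\step{Near pairs}
If $I(b,b')\ne0$, the cell containing $b^\circ$ meets a long component. Let $n$ be the number of jumps of $\omega_1$ and $\omega_2$ within distance $3R$ of a given cell. By Hölder's inequality, \eqref{eq:moments} and Proposition~\ref{prop:long},
\[
\Exp\big[n^2;\ \text{the cell meets a long component}\big]\le CR^{2d+2}(\delta T^D)^{1-\gamma}.
\]
There are at most $3t|V|$ relevant cells. After increasing $D$, the near pairs thus contribute at most
\begin{equation}\label{eq:error}
t\,|V|\,\varepsilon(k)\,\delta T^D
\end{equation}
to the expectation of \eqref{eq:positive}. The factor $\delta$ is what we gain by omitting the short cycles.

\step{Far pairs}
A component that contains a far pair is automatically long. Hence $\Exp\,I(b,b')$ is given exactly by \eqref{eq:identity}. For functions $f,g$ on $V$, define
\[
B(f,g)=\Big(\frac Jz\Big)^2\sum_{x\sim y}\ \sum_{x'\sim y'}\alpha_{xy}\overline{\alpha_{x'y'}}\,f(x-y')\,g(x'-y),
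\]
where the sums run over ordered pairs. Let $B_R$ be the same sum restricted to $|x-x'|>R$, and write $G_s=G(\cdot,s)$. By Proposition~\ref{prop:limit}, the far pairs contribute
\begin{equation}\label{eq:far}
4\int_{2T<|s|<2t}(2t-|s|)\,B(G_s,G_{-s})\,ds+4\int_{|s|\le2T}(2t-|s|)\,B_R(G_s,G_{-s})\,ds .
\end{equation}
Since $\alpha_{yx}=-\alpha_{xy}$ and
\[
\frac Jz\sum_{x\sim y}\alpha_{xy}\,e^{ipx-ip'y}=|V|\,1_{\{p'=p+k\}}\big(\varepsilon(p+k)-\varepsilon(p)\big),
\]
we have
\begin{equation}\label{eq:B}
B(f,g)=-\sum_p\big(\varepsilon(p+k)-\varepsilon(p)\big)^2\,\hat f(p)\,\hat g(p+k).
\end{equation}
In particular, $B(f,g)\le0$ if both Fourier transforms are non-negative.

\step{Far pairs at short times}
Let $0<|s|\le2T$. By the second bound in \eqref{eq:flat}, replacing $G$ with $G^\flat$ changes $B_R(G_s,G_{-s})$ by at most $C|V|\varepsilon(k)\delta(T/|s|)^{1/2}$. By the first bound, replacing then $B_R$ with $B$ costs at most $C|V|\varepsilon(k)R^d\delta T^D$. Finally, $B(G^\flat_s,G^\flat_{-s})\le0$ by \eqref{eq:B}. After increasing $D$, the second term of \eqref{eq:far} is therefore bounded above by \eqref{eq:error}.

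\step{Conclusion}
Taking the expectation of \eqref{eq:positive}, we have shown that
\[
\int_{2T<|s|<2t}(2t-|s|)\sum_p\big(\varepsilon(p+k)-\varepsilon(p)\big)^2\,\hG(p,s)\,\hG(p+k,-s)\,ds\le t\,|V|\,\varepsilon(k)\,\delta T^D .
\]
All terms on the left are non-negative. We keep only $p=0$ and $\mp s\in[t/2,t]$, which is allowed because $t\ge\delta^{-\kappa}>4T$. As $\hG$ is non-increasing in $|s|$, we obtain
\[
\frac{t^2}2\,\varepsilon(k)^2\,\hG(0,\mp t)\,\hG(k,\pm t)\le t\,|V|\,\varepsilon(k)\,\delta T^D .
\]
Since $2T^D\le\delta^{-\kappa}$, this is \eqref{eq:IR}.
\end{proof}

\end{document}
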